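\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{openproblem}[theorem]{Open Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand\eps{\varepsilon}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\E{\mathbf E}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\bH{\mathbf H}
\newcommand\cW{\mathcal W}
\newcommand\cE{\mathcal E}
\newcommand\sd{\mathsf d}
\newcommand\dg{\mathrm{diag}}
\newcommand\HS{\mathrm{HS}}
\newcommand\Var{\mathbf{Var}}
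\DeclareMathOperator\Tr{Tr}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[The Anderson Hamiltonian at High Energies]{The Three-Dimensional Anderson Hamiltonian at High Energies: Weyl's Two-Term Law and Quantum Ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\subset\R^3$ be a smooth bounded domain, let $\xi$ be a white noise, and let $N$ be the eigenvalue counting function of the renormalized Dirichlet operator $-\Delta+\ka\xi$. We prove that the following hold almost surely, for every $\ka>0$.\\
(1) {\bf Sharp remainder:} $N(\la)=\frac{|D|}{6\pi^2}\la^{3/2}+O(\la)$.\\
(2) {\bf Two-term law:} If the periodic billiard trajectories have measure zero, then the remainder is $-\frac{|\partial D|}{16\pi}\la+o(\la)$. Without this condition, the coefficient of $\la$ is correct up to an error that is exponentially small in $\ka^2$.\\
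(3) {\bf Quantum ergodicity:} Under the same condition, almost all eigenfunctions equidistribute in $D$, even if the billiard is integrable.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setup}
Let $D\subset\R^3$ be bounded, open and connected, with $C^\infty$ boundary. Let $H_0=-\Delta$ be its Dirichlet Laplacian, let $\xi$ be a white noise on $\R^3$, and let $\ka>0$. The Anderson Hamiltonian (AH) is the operator
\[H=\lim_{\eps\to0}H_\eps,\qquad H_\eps=H_0+\ka\xi_\eps+C_\eps,\]
where $\xi_\eps$ is a mollification of $\xi$ and the $C_\eps$ are diverging constants (see Section \ref{S:ren}). We write $\la_1\le\la_2\le\cdots$ for its eigenvalues, $(\psi_n)$ for any corresponding orthonormal eigenbasis, and $N(\la)=\#\{n:\la_n\le\la\}$.

Weyl's conjecture asserts that the counting function $N_0$ of $H_0$ is within $o(\la)$ of
\[\cW(\la)=\frac{|D|}{6\pi^2}\la^{3/2}-\frac{|\partial D|}{16\pi}\la.\]
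Seeley \cite{See} proved that the error is $O(\la)$. Ivrii \cite{Ivr} proved the conjecture when the periodic billiard trajectories have measure zero. For $H$, only the leading term is known \cite{MvZ}.

Gaudreau Lamarre and Pan \cite{GP2} recently studied how a singular noise competes with the geometry of $\partial D$ in the small-time mass of the parabolic Anderson model. Their method requires finite moments, which excludes the three-dimensional white noise. In \cite[Section 3.3]{GP2}, they single out this noise as the threshold at which renormalization effects become as large as the boundary term. We address the spectral form of that competition, without the smoothing provided by the heat semigroup.

\begin{problem}\label{Prob}
Does the noise alter the second term in Weyl's law for $H$? What does it do to the eigenfunctions at high energy?
\end{problem}

\subsection{Main Results}

\begin{notation}
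Consider the unit speed billiard flow on $D\times S^2$. Let $T_D\in(0,\infty]$ be the supremum of those $T$ for which the periodic trajectories of length at most $T$ form a null set. Ivrii's condition is $T_D=\infty$. It holds, for example, in convex domains with analytic boundary; see \cite{SV}. We set $e^{-\infty}=0$.
\end{notation}

\begin{theorem}\label{T:Weyl}
There are an absolute constant $c>0$ and a constant $C_D$ such that, for every $\ka>0$, almost surely,
\begin{equation}\label{E:main}
\limsup_{\la\to\infty}\frac{|N(\la)-\cW(\la)|}{\la}\le C_D\,e^{-c\ka^2T_D}.
\end{equation}
In particular, almost surely:
\begin{enumerate}
\item In every smooth domain, $N(\la)=\frac{|D|}{6\pi^2}\la^{3/2}+O(\la)$.
\item If $T_D=\infty$, then $N(\la)=\frac{|D|}{6\pi^2}\la^{3/2}-\frac{|\partial D|}{16\pi}\la+o(\la)$.
\end{enumerate}
\end{theorem}

Thus, under Ivrii's condition, the first two terms of $N$ do not detect the noise. The eigenfunctions do.

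\begin{theorem}\label{T:QE}
Suppose that $T_D=\infty$. Let $\ka>0$ and $\varphi\in L^\infty(D)$. Almost surely,
\[\lim_{\la\to\infty}\frac1\la\sum_{\la\le\la_n\le\la+\sqrt\la}\left|\int_D\varphi\,|\psi_n|^2-\frac1{|D|}\int_D\varphi\right|^2=0.\]
\end{theorem}

\begin{remark}
By Theorem \ref{T:Weyl}, this sum has $(1+o(1))|D|\la/4\pi^2$ terms. No ergodicity of the billiard is assumed. The theorem applies to the ball, where it is false for $\ka=0$ because the modes of large angular momentum avoid the center.
\end{remark}

\subsection{Interpretation}
Here is a heuristic explanation. At energy $k^2$, second-order perturbation theory replaces $\ka\xi$ by $-\ka^2$ times the value at $r=0$ of the free Green function
\[\frac{e^{ikr}}{4\pi r}=\frac1{4\pi r}+\frac{ik}{4\pi}+O(k^2r).\]
This leaves three mechanisms.
\begin{enumerate}
\item {\bf Renormalization:} The divergent term is cancelled by $C_\eps$.
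\item {\bf Geometry:} The boundary displaces the eigenvalues near $k^2$ by an amount of order $k$.
\item {\bf Scattering:} The term $i\ka^2k/4\pi$ also has order $k$, so the noise is not a small perturbation at the precision we need. However, this term is imaginary. It gives waves a mean free path $4\pi/\ka^2$, independent of $k$, without shifting their energy.
\end{enumerate}
Scattering damps a periodic orbit of length $T$ by the factor $e^{-\ka^2T/8\pi}$, which accounts for the form of \eqref{E:main}. It also randomizes the direction of propagation, which accounts for Theorem \ref{T:QE}.

\subsection{Earlier Works}
The three-dimensional AH was constructed on boxes by Labb\'e \cite{Lab}, and on bounded domains by Matsuda and van Zuijlen \cite{MvZ}. The leading term of Weyl's law is due to Mouzard \cite{Mou} on surfaces and to \cite{MvZ} in our setting. For planar domains, Gaudreau Lamarre and Pan \cite{GP1} recovered the length of the boundary from the heat trace of the AH; such expansions do not yield a second term for $N$. Sharp remainders for singular deterministic potentials are proved in \cite{FS,HS,HWZ}. Those potentials are integrable functions, whereas $\xi$ has H\"older regularity below $-3/2$. We know of no earlier sharp remainder, second term or quantum ergodicity theorem for the three-dimensional AH.

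\subsection{Organization and Outline of the Proof}
Section \ref{S:context} lists the results that we import and some consequences of Theorem \ref{T:Weyl}. Section \ref{S:open} contains open problems. Section \ref{S:tools} states and proves four propositions, from which we deduce the two theorems in Sections \ref{S:Weyl} and \ref{S:QE}.

The first step is a second-order expansion of $(H+k^2)^{-1}$ with a small remainder in operator norm. We obtain it by applying Gaussian concentration, one scale at a time, to the logarithm of the landscape function of \cite{FM}. Exponential changes of unknown are used for the AH in \cite{MvZ}. The idea of controlling renormalized objects by their derivative in the noise comes from \cite{LOTT}. This step reduces $H$ to a Gaussian matrix.

The second step is a local law for that matrix. Here we borrow the strategy that Black, Drogin and Hern\'andez \cite{BDH1,BDH2} developed for the lattice Anderson model: the noncommutative Khintchine inequality, an $L^4$ bound that feeds the Poincar\'e inequality, and self-consistent equations for one and two resolvents. Our equation is not scalar, because there is no translation invariance. Its stability comes from Ward identities, in the spirit of \cite{AEK}.

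Finally, we interpolate between $H_0$ and the Gaussian matrix while keeping the total damping constant. The leading terms then cancel exactly in the counting function.

\section{Geometry and Renormalization}\label{S:context}

\subsection{Geometry}
Let $\sd(x)=\mathrm{dist}(x,\partial D)$ and $\Pi_j=\mathbf 1_{[j-1,j)}(\sqrt{H_0})$. Let $e_x(\mu)$ be the kernel of $\mathbf 1_{[0,\mu]}(\sqrt{H_0})$ at $(x,x)$. Throughout, $C$ denotes constants that depend only on $D$. The following facts about $H_0$ are classical.

\begin{theorem}\label{T:classical}\leavevmode
\begin{enumerate}
\item \cite{SS} One has $\|\Pi_j\|_{2\to\infty}\le Cj$ and $\|\Pi_j\|_{2\to5}\le Cj^{2/5}$. By interpolation, $\|\Pi_j\|_{2\to4}\le Cj^{1/3}$.
\item \cite[Section 17.5]{Hor} One has $|e_x(\mu)-\mu^3/6\pi^2|\le C\mu^2/\sd(x)$ for $\mu>0$.
\item \cite{See} One has $N_0(\la)-\cW(\la)=O(\la)$.
\item \cite{Ivr}, \cite[Section 29.3]{Hor} There is $t_0>0$ such that, if $\hat\chi\in C_c^\infty(-t_0,t_0)$ equals $1$ near $0$, then $\int_0^\infty\chi(k-\mu)(N_0-\cW)(\mu^2)\,d\mu=o(k^2)$ as $k\to\infty$.
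\item \cite{SV}, \cite[Chapter 24]{Hor} Almost every billiard trajectory has finitely many reflections in finite time, all transversal. Singularities of the Dirichlet wave equation that start on such trajectories propagate along them.
\end{enumerate}
\end{theorem}

To see that $T_D>0$, note that the inward normals along a small piece of $\partial D$ lie in a proper cone. The velocity jumps of a short trajectory therefore cannot sum to zero.

\subsection{Renormalization}\label{S:ren}
Fix an even probability density $\rho\in C_c^\infty(\R^3)$. Let $\rho_\eps=\eps^{-3}\rho(\cdot/\eps)$ and $\xi_\eps=\rho_\eps*\xi$. We use only one result from the theory of singular stochastic PDEs.

\begin{theorem}[\cite{MvZ}]\label{T:MvZ}
There are deterministic constants $C_\eps$, depending on $\ka$, such that $H_\eps$ converges in probability, in the norm resolvent sense, to a self-adjoint operator $H$ with discrete spectrum. Each eigenvalue converges in probability.
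\end{theorem}

Our results hold for any such choice of $C_\eps$.

\subsection{Consequences}
Inverting $\cW$ and taking a Laplace transform in Theorem \ref{T:Weyl} gives the following.

\begin{corollary}
If $T_D=\infty$, then almost surely, with $k_n=(6\pi^2n/|D|)^{1/3}$,
\[\la_n=k_n^2+\frac{\pi|\partial D|}{4|D|}k_n+o(k_n),\qquad
\Tr e^{-tH}=\frac{|D|}{(4\pi t)^{3/2}}-\frac{|\partial D|}{16\pi t}+o(t^{-1}),\]
as $n\to\infty$ and $t\to0$. In particular, one sample of the spectrum determines $|D|$ and $|\partial D|$, with no knowledge of $\ka$.
\end{corollary}

For the total mass, \cite{GP2} conjectures a $\ka$-dependent term of the same order as the boundary term. The corollary shows that the trace has no such term.

\section{Open Problems}\label{S:open}
We do not address Ivrii's conjecture that $T_D=\infty$ in every smooth Euclidean domain. The decay in $\ka$ in \eqref{E:main} suggests that a rougher noise makes it unnecessary.

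\begin{openproblem}
Suppose that the spectral density of the noise grows like a small power. Does $N$ have an expansion with remainder $o(\la)$ on every smooth compact $3$-manifold with boundary?
\end{openproblem}

\begin{openproblem}
What is the true order of $N-\cW$? Do all the $|\psi_n|^2$ equidistribute, with no exceptional subsequence?
\end{openproblem}

\section{Resolvent Estimates and Proof Architecture}\label{S:tools}

\subsection{Main Statements}

\begin{notation}
We fix $\ka>0$ and $\eta\in(0,1]$, and let $k$ be large. Constants in $\lesssim$ and $O(\cdot)$, and rates in $o(\cdot)$, may depend on $D,\rho,\ka,\eta$. Recall that $C$ depends only on $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(k^{-p})$ for every $p$, uniformly in small $\eps$. We set
\begin{gather*}
\delta=10^{-4},\qquad\nu=k^{2\delta-1/2},\qquad\La=k^{1/100},\qquad K=k\La,\\
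R=(H_0+k^2)^{-1},\qquad P=\mathbf 1_{[0,K^2]}(H_0),\qquad Q=1-P,\qquad z(y)=k^2+iyk,\\
\om=\frac{\ka^2}{4\pi},\qquad\tau=1+\ka^2,\qquad\gamma=\frac{ik}{4\pi},\qquad\cE=e^{-\om T_D/32}.
\end{gather*}
Functions act by multiplication, and $B_\dg(x)=B(x,x)$ is the diagonal of the kernel of $B$. Resolvents of operators on the range of $P$ are extended by zero to $L^2(D)$.
\end{notation}

\subsubsection{Removing the High Frequencies}
Let $g_\eps=\rho_\eps*\rho_\eps$ and $\mathsf c_\eps=\int g_\eps(x)(4\pi|x|)^{-1}dx$. Define
\[R_1=-\ka R\xi_\eps R,\qquad R_2=\ka^2R(\xi_\eps R\xi_\eps-\mathsf c_\eps)R.\]

\begin{proposition}\label{P:UV}
W.o.p., $H_\eps+k^2>0$, $\|R_j\|\lesssim k^{-2}\nu^j$ for $j=1,2$, and
\[\|(H_\eps+k^2)^{-1}-R-R_1-R_2\|\lesssim k^{-2}\nu^3.\]
\end{proposition}

Write $R(x,x')=\frac{e^{-k|x-x'|}}{4\pi|x-x'|}-h(x,x')$. By the maximum principle, $0\le h(x,x')\le1/(4\pi\sd(x'))$. Define a deterministic function and a Gaussian matrix by
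\[\si=(PR)_\dg+\frac k{4\pi}+h_\dg\mathbf 1_{\{\sd>1/K\}},\qquad\bH=P(H_0+\ka\xi+\ka^2\si)P.\]
By Theorem \ref{T:classical}-(1), $\|\si\|_\infty\lesssim K$. We set $\la_n(\bH)=\infty$ when $n$ exceeds the rank of $P$.

\begin{proposition}\label{P:red}
W.o.p.,
\begin{gather}
\sup_n\big|\min\{\la_n,2k^2\}-\min\{\la_n(\bH),2k^2\}\big|\le k\La^{-1/4},\label{E:red1}\\
\|(H-z(\eta))^{-1}-(\bH-z(\eta))^{-1}\|\le k^{-1}\La^{-1/4}.\label{E:red2}
\end{gather}
\end{proposition}

\subsubsection{The Damped Laplacian}
The deviation of the Green function of $H_0$ from the free one is measured by
\[\ell_k(x,y)=\frac1k\big[(H_0-z(y))^{-1}-R\big](x,x)-\frac{1+i}{4\pi}.\]
We count eigenvalues with the smooth step function
\[F_y(\la)=F\Big(\frac{\la-k^2}{yk}\Big),\qquad F(t)=\int_t^\infty\frac{2\,dv}{\pi(1+v^2)^2}.\]
It satisfies the following form of Pleijel's formula \cite{Ple}, which one checks by differentiation:
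\begin{equation}\label{E:Pleijel}
F_y(\la)=-\frac1\pi\Im\log(\la-z(y))-\frac{yk}\pi\Re\frac1{\la-z(y)}.
\end{equation}

\begin{proposition}\label{P:free}
For every fixed $y>0$,
\begin{align*}
\limsup_{k\to\infty}\|\ell_k(\cdot,y)\|_2&\le C(y+y^{-1})e^{-yT_D/32},\\
\limsup_{k\to\infty}k^{-2}|\Tr F_y(H_0)-\cW(k^2)|&\le Ce^{-yT_D/32}.
\end{align*}
\end{proposition}

Let $m_0(\cdot,y)=(P(H_0-z(y))^{-1})_\dg$, and define
\[\si_0=\Re m_0(\cdot,\tau),\qquad M_0=P(H_0-z(\eta+\om))^{-1},\qquad u_0=(M_0)_\dg-\si_0-\gamma.\]
Theorem \ref{T:classical}-(1) gives $\|\si_0\|_\infty\lesssim K$. It also shows that the frequencies above $K$ contribute $O(1/\La)$ to $\ell_k$. Hence, for fixed $y$,
\[m_0(\cdot,y)=\si-h_\dg\mathbf 1_{\{\sd>1/K\}}+\gamma+k\ell_k(\cdot,y)+O(k/\La).\]
Since $\|h_\dg\mathbf 1_{\{\sd>1/K\}}\|_2^2\lesssim K$, Proposition \ref{P:free} implies
\begin{equation}\label{E:det}
\|\si-\si_0\|_2+\|u_0\|_2\le Ck(\tau/\eta)\cE+o(k).
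\end{equation}

\subsubsection{The Local Law}
Let $s\in[0,1]$, and let $V$ be a deterministic real function with $\|V\|_\infty\le Ak$, where $A\lesssim\La$. Define
\begin{equation}\label{E:G}
\bH_{s,V}=P(H_0+\sqrt s\,\ka\xi+s\ka^2\si_0+V)P,\qquad G=(\bH_{s,V}-z(y))^{-1},\qquad m=\E G_\dg.
\end{equation}

\begin{proposition}\label{P:local}
The following hold for large $k$, uniformly in $s$, $V$, $x\in D$ and $y\in[\eta,\tau]$.
\begin{enumerate}
\item $\E|G(x,x)|^2\lesssim k^2\La^6$ and $\Var[G(x,x)]\le k^{3/2}$.
\item $\|m-\si_0\|_\infty\le Ck(A+\tau^2)/\eta$.
\item If $V=0$ and $y=\eta+(1-s)\om$, then $\|m-\si_0-\gamma\|_1\le Ck(\tau/\eta)^6\cE+o(k)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{P:UV}}
Embed a neighborhood of $\overline D$ in a flat cubic torus $\T$ and periodize $\xi$. For small $\eps$, this does not change $\xi_\eps$ on $D$. For real $\zeta\in C^\infty(\T)$ and $a\in\R$, consider the equation $(-\Delta+\ka\zeta+a)e^W=k^2$ on $\T$, that is,
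\begin{equation}\label{E:Ric}
-\Delta W-|\nabla W|^2+\ka\zeta+a=k^2e^{-W}.
\end{equation}
It has a real solution exactly when $-\Delta+\ka\zeta+a>0$, and that solution is unique. Let $\|f\|_*=\|f\|_\infty+k^{-1/2}[f]_{C^{1/2}}$.

\begin{lemma}\label{L:hol}
There are $r_0\in(0,1/20)$, independent of $k\ge1$, and operators $\mathcal G(W)$ and $\mathcal A(W,W')$, holomorphic in $W,W'$ on the ball of radius $2r_0$ in $C(\T;\mathbb C)$, with the following properties.
\begin{enumerate}
\item $\|\mathcal G(W)\|_{L^2(D)\to L^2(D)}\le Ck^{-2}$. If $W$ is real and solves \eqref{E:Ric}, then $H_0+\ka\zeta+a$ is positive, with inverse $\mathcal G(W)$.
\item $\|\mathcal A(W,W')f\|_*\le Ck^{-1/2}\|f\|_2$. If $W,W'$ solve \eqref{E:Ric} for $\zeta,\zeta'$, with the same $a$ and $k$, then $W'-W=\ka\mathcal A(W,W')(\zeta'-\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\begin{align*}
\mathcal G(W)&=e^W(-\nabla\cdot e^{2W}\nabla+k^2e^W)^{-1}e^W,\\
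\mathcal A(W,W')&=-\Big(-\nabla\cdot e^{W+W'}\nabla+k^2\int_0^1e^{(1-s)W+sW'}ds\Big)^{-1}e^{W+W'}.
\end{align*}
The first inverse is taken on $H^1_0(D)$ and the second on $\T$. The identity in (1) is the ground state transformation. For the identity in (2), subtract the two equations and multiply by $e^{W+W'}$.

Both inverses are given by Neumann series around $(k^2-\Delta)^{-1}$. For the first, use the norm $\|\nabla v\|_2+k\|v\|_2$. For the second, use $\|v\|_X=\|\nabla v\|_6+k\|v\|_6$. By the Mikhlin multiplier theorem,
\[\|(k^2-\Delta)^{-1}(\nabla\cdot J+kf)\|_X\le C(\|J\|_6+\|f\|_6),\]
so the series converges when $r_0$ is small. The Sobolev and Morrey inequalities give $\|(k^2-\Delta)^{-1}f\|_X\le C\|f\|_2$ and $\|v\|_*\le Ck^{-1/2}\|v\|_X$, which yields the bound.
\end{proof}

\begin{lemma}\label{L:conc}
Let $\mathcal S\subset C^\infty(\T)$ be a Borel set, invariant under the maps $x\mapsto x_0\pm x$, with $\mathbf P[\xi_\eps\in\mathcal S]\ge3/4$. Let $\Phi:\mathcal S\to C(\T;\R)$ commute with these maps and satisfy $\|\Phi(\zeta)-\Phi(\zeta')\|_*\le L\|\zeta-\zeta'\|_2$. For large $k$, there is a deterministic $b\in\R$ such that
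\[\mathbf P\big[\xi_\eps\in\mathcal S,\ \|\Phi(\xi_\eps)-b\|_\infty>k^\delta L\big]\le e^{-k^\delta}.\]
\end{lemma}

\begin{proof}
A real $L'$-Lipschitz function $f$ on $\mathcal S$ extends to $L^2(\T)$ with the same constant. The covariance of $\xi_\eps$ is at most the identity. Gaussian concentration therefore gives
\[\mathbf P[\xi_\eps\in\mathcal S,\ |f(\xi_\eps)-b_f|>(t+2)L']\le2e^{-t^2/2},\]
where $b_f$ is any median of $f(\xi_\eps)$ conditional on $\xi_\eps\in\mathcal S$.

For $f=\Phi(\cdot)(x)$, we can take $L'=L$ and a median $b$ that does not depend on $x$. For $f=\Phi(\cdot)(x)-\Phi(\cdot)(x')$, we can take $L'=L(k|x-x'|)^{1/2}$. Here $b_f=0$, by the reflection that exchanges $x$ and $x'$.

Take nested grids of mesh comparable to $2^{-j}/k$, $j\ge0$. Apply the bound with $t=k^{2\delta/3}+j$ to the points of the coarsest grid and to neighboring pairs in the $j$th grid. The failure probabilities sum to at most $e^{-k^\delta}$. Outside these events, chaining and the continuity of $\Phi(\xi_\eps)$ give
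\[\|\Phi(\xi_\eps)-b\|_\infty\le CL\sum_{j\geq0}2^{-j/2}(k^{2\delta/3}+j+2)\le k^\delta L.\qedhere\]
\end{proof}

\subsubsection{Step 1: Descending Through the Scales}
Fix $\eps$. Call $(a,k)$ \emph{$(r,q)$-good} if, outside an event of probability $q$, equation \eqref{E:Ric} with $\zeta=\xi_\eps$ has a solution with $\|W\|_\infty\le r$. By the maximum principle and the Gaussian tail of $\|\xi_\eps\|_\infty$, the pair $(k^2,k)$ is $(r_0,e^{-k^\delta})$-good once $k$ is large enough in terms of $\eps$.

Suppose that $(a,k)$ is $(r_0,q)$-good, with $q\le1/4$ and $k\ge k_0$, where $k_0$ is large and independent of $\eps$. Set $q'=q+e^{-k^\delta}$. By Lemmas \ref{L:hol} and \ref{L:conc}, there is $|b|\le2r_0$ such that $\|W-b\|_\infty\lesssim k^{\delta-1/2}$ outside an event of probability $q'$. The function $W-b$ solves \eqref{E:Ric} with $k$ replaced by $k'=ke^{-b/2}$. Thus $(a,k')$ is $(\nu',q')$-good, where $\nu'=(k')^{2\delta-1/2}$.

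On the corresponding event, $\Gamma=(-\Delta+\ka\xi_\eps+a)^{-1}$ preserves positivity and $e^{-\nu'}\le k'^2\Gamma1\le e^{\nu'}$. Hence $\sum_{n\ge1}(k'^2/2)^n\Gamma^n1$ converges, with values between $(2e^{\nu'}-1)^{-1}$ and $(2e^{-\nu'}-1)^{-1}$. Its logarithm solves \eqref{E:Ric} for the pair $(a-k'^2/2,k'/\sqrt2)$. This pair is therefore $(r_0,q')$-good.

We iterate until $k<k_0$. This produces a decreasing sequence of \emph{scales} $k'$, with consecutive ratios in $[2/3,3/4]$. It starts as high as we like and ends near $k_0$. The probabilities $e^{-k^\delta}$ are summable along it. So for each scale $k$ there is a deterministic $a$ such that $\|W\|_\infty\le\nu$ w.o.p.

\subsubsection{Step 2: Expansion at One Scale}
Fix such a pair $(a,k)$. For constants $b_1,b_2$ to be chosen and small $t$, let $W^t$ solve \eqref{E:Ric} with $(\zeta,a)$ replaced by $(t\zeta,k^2+tb_1+t^2b_2)$. It is analytic in $t$, and $W^t=tW_1+t^2W_2+\cdots$ with
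\begin{equation}\label{E:W12}
W_1=-(k^2-\Delta)^{-1}(\ka\zeta+b_1),\qquad W_2=(k^2-\Delta)^{-1}\big(|\nabla W_1|^2+\tfrac12k^2W_1^2-b_2\big).
\end{equation}
Apply Lemma \ref{L:hol}-(2) to $W^t$ and expand in $t$. With primes referring to $\zeta'$, this gives
\[W_1'-W_1=\ka\mathcal A(0,0)(\zeta'-\zeta),\qquad W_2'-W_2=\ka\,d\mathcal A_{(0,0)}[W_1,W_1'](\zeta'-\zeta).\]

By Cauchy's estimates, $W-W_1$ satisfies the hypothesis of Lemma \ref{L:conc} on $\{\|W\|_\infty\le\nu\}$, with $L\lesssim k^{-1/2}\nu$. Changing $b_1$ adds a constant to $W_1$. We can thus choose $b_1$ so that $\|W-W_1\|_\infty\le\nu^2$ w.o.p.

On the set where both bounds hold, $W-W_1-W_2$ satisfies the hypothesis with $L\lesssim k^{-1/2}\nu^2$. We can thus choose $b_2$ so that, w.o.p.,
\begin{equation}\label{E:Wexp}
\|W_1\|_\infty\le2\nu,\qquad\|W_2\|_\infty\le2\nu^2,\qquad\|W-W_1-W_2\|_\infty\le\nu^3.
\end{equation}

The variable $W_j(0)$ is a Gaussian polynomial of degree $j$. By hypercontractivity and the Paley--Zygmund inequality, \eqref{E:Wexp} implies $\E[W_j(0)^2]\lesssim\nu^{2j}$. Moreover,
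\[\E|\nabla W_1(0)|^2+k^2\Var[W_1(0)]=\ka^2\big((k^2-\Delta)^{-1}g_\eps\big)(0)=\ka^2\mathsf c_\eps+O(k).\]
Taking expectations in \eqref{E:W12}, we find
\begin{equation}\label{E:b12}
|b_1|\lesssim k^2\nu,\qquad|b_2-\ka^2\mathsf c_\eps|\lesssim k^2\nu^2.
\end{equation}

\subsubsection{Step 3: The Resolvent}
Say that an element $X$ of a Banach space \emph{expands as} $X_0+X_1+X_2$ if $\|X_j\|\lesssim\nu^j$ and $\|X-X_0-X_1-X_2\|\lesssim\nu^3$. Suppose that $\Phi$ is holomorphic and bounded on a ball of fixed radius around $X_0$. Cauchy's estimates on a disc of radius comparable to $1/\nu$ show that $\Phi(X)$ then expands as the sum of the first three Taylor coefficients of $t\mapsto\Phi(X_0+tX_1+t^2X_2)$.

Apply this to \eqref{E:Wexp} and $\Phi=k^2\mathcal G$. We see that $X=k^2(H_0+\ka\xi_\eps+a)^{-1}$ expands according to the Taylor coefficients of
\[k^2\big(H_0+k^2+t(\ka\xi_\eps+b_1)+t^2b_2\big)^{-1}.\]
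Now let $\tilde k\in[k,2k]$. By \eqref{E:b12}, the number
\[v=k^{-2}\big[(\tilde k^2-k^2)-b_1-(b_2-\ka^2\mathsf c_\eps)\big]\]
expands as the sum of its three displayed terms. Apply the same principle to $\Phi(X,v)=X(1+vX)^{-1}$. The resulting coefficients are those of $k^2(H_0+\tilde k^2+t\ka\xi_\eps+t^2\ka^2\mathsf c_\eps)^{-1}$. Set $\beta=a-k^2-b_1-b_2+\ka^2\mathsf c_\eps$, which is deterministic and does not depend on $\tilde k$. W.o.p., $H_0+\ka\xi_\eps+\beta+\tilde k^2$ is positive and
\begin{equation}\label{E:beta}
\|(H_0+\ka\xi_\eps+\beta+\tilde k^2)^{-1}-R-R_1-R_2\|\lesssim k^{-2}\nu^3,\qquad\|R_j\|\lesssim k^{-2}\nu^j,
\end{equation}
where $R,R_1,R_2$ are taken at $\tilde k$.

\subsubsection{Step 4: The Renormalization Constant}
Let $k<k'$ be consecutive scales, with constants $\beta,\beta'$. Both satisfy \eqref{E:beta} at $\tilde k=k'$. The top eigenvalues of the two resolvents are comparable to $k^{-2}$ and differ by $O(k^{-2}\nu^3)$. Hence $|\beta-\beta'|\lesssim k^2\nu^3=k^{1/2+6\delta}$.

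At the lowest scale, \eqref{E:beta} shows that $|\la_1(H_\eps)-C_\eps+\beta|\lesssim1$ with probability at least $3/4$. Since $\la_1(H_\eps)$ converges in probability, $|\beta-C_\eps|\lesssim1$ there. Summing a geometric series, $|\beta-C_\eps|\lesssim k^2\nu^3$ at every scale. We may therefore replace $\beta$ by $C_\eps$ in \eqref{E:beta}. Every large $\tilde k$ lies in $[k,2k]$ for some scale $k$, so Proposition \ref{P:UV} follows.

\subsection{Proof of Proposition \ref{P:red}}

\begin{lemma}\label{L:NCK}
Let $A,B$ be deterministic Hilbert--Schmidt operators on $L^2(D)$, with $A$ of rank $n$. Set $\mathsf a(x)=\|A\delta_x\|_2$ and $\mathsf b(x)=\|B^*\delta_x\|_2$, and suppose that $\mathsf a$ is bounded. For $p\ge2$ and $\eps\ge0$, with $\xi_0=\xi$,
\[\E[\|A\xi_\eps B\|^p]^{1/p}\le C_p\,n^{1/p}\big(\|A\mathsf b\|+\|\mathsf aB\|\big).\]
\end{lemma}

\begin{proof}
Let $X=A\xi_\eps B$. The noncommutative Khintchine inequality \cite{LP} states that
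\[\E\Tr|X|^p\le C_p\big(\Tr(\E XX^*)^{p/2}+\Tr(\E X^*X)^{p/2}\big).\]
Since $\E|\langle\xi_\eps,f\rangle|^2\le\|f\|_2^2$, expanding in an orthonormal basis gives $\E XX^*\le A\mathsf b^2A^*$ and $\E X^*X\le B^*\mathsf a^2B$. Both expectations have the same trace, which is at most $n\|A\mathsf b\|^2$.
\end{proof}

We always have $n\lesssim K^3$. Taking $p$ large, the lemma gives bounds w.o.p.\ at the cost of a factor $k^\delta$. By Theorem \ref{T:classical}-(1),
\[\|R\|_{2\to\infty}\lesssim k^{-1/2},\qquad\|QR\|_{2\to\infty}\lesssim K^{-1/2},\qquad\|PR^{1/2}\|_{2\to\infty}\lesssim K^{1/2}.\]
Hence, w.o.p.,
\begin{equation}\label{E:lin}
\|PR\xi_\eps RQ\|\le k^{\delta-5/2}\La^{-1/2},\qquad\|R^{1/2}P\xi PR^{1/2}\|\le k^{\delta-1/2}\La^{1/2}.
\end{equation}

\subsubsection{The Second-Order Term}
Let $A=PR$ and $\Xi=\xi_\eps QR\xi_\eps$. We claim that, w.o.p.,
\begin{equation}\label{E:quad}
\|A(\Xi-\E\Xi)A\|\le k^{\delta-3}\La^{-1/2}.
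\end{equation}
Let $\xi'$ be an independent copy of $\xi$, and let $B=QR\xi'_\eps A$. By Jensen's inequality and a rotation of $(\xi,\xi')$ by $\pi/4$, the $L^p$ norm of the left side of \eqref{E:quad} is at most twice that of $\|A\xi_\eps B\|$. We apply Lemma \ref{L:NCK} conditionally on $\xi'$, and bound the two terms.

First, $\|\mathsf aB\|\lesssim k^{-1/2}\|B\|$, and the moments of $\|B\|$ are bounded as in \eqref{E:lin}. Second, by H\"older's inequality and interpolation,
\[\|A\mathsf b\|\le\|A\|^{1-2/p}\|A\|_{2\to\infty}^{2/p}\|\mathsf b\|_p\lesssim k^{-2+3/p}\|\mathsf b\|_p.\]
Here $\mathsf b(x)=\|A\xi'_\eps QR\delta_x\|_2$ is the norm of a Gaussian vector, and
\[\E\,\mathsf b(x)^2\le\|\mathsf a\|_\infty^2\|QR\delta_x\|_2^2\lesssim(kK)^{-1}.\]
All its moments are comparable. Both terms thus have $L^p$ norm $O(k^{-3+C/p}\La^{-1/2})$, which proves \eqref{E:quad}.

The kernel of $\E\Xi$ is
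\[g_\eps(x-x')\Big[\frac{e^{-k|x-x'|}}{4\pi|x-x'|}-h(x,x')-PR(x,x')\Big].\]
A real function $f$ in the range of $P$, extended by zero, is Lipschitz and is $O(\sd)$. In the first term, we write $2f(x)f(x')=f(x)^2+f(x')^2-(f(x)-f(x'))^2$. In the other two, we use dominated convergence. This shows that, for fixed $k$,
\begin{equation}\label{E:mean}
\lim_{\eps\to0}P(\E\Xi-\mathsf c_\eps)P=-P\Big(\frac k{4\pi}+h_\dg+(PR)_\dg\Big)P.
\end{equation}
Hardy's inequality $\|\sd^{-1}R^{1/2}\|\le C$ gives $\|Rh_\dg\mathbf 1_{\{\sd\le1/K\}}R\|\lesssim k^{-3}\La^{-1}$.

\subsubsection{Comparison of the Resolvents}
Let $X=(H_\eps+k^2)^{-1}$ and $X'=(\bH+k^2)^{-1}$. By \eqref{E:lin}, $\|\si\|_\infty\lesssim K$ and a Neumann series, w.o.p.\ $\bH+k^2>0$ and
\[X'=A-\ka A\xi A+\ka^2A(\xi A\xi-\si)A+O(k^{3\delta-7/2}\La^{3/2}).\]
Compare this with Proposition \ref{P:UV}, using \eqref{E:lin}--\eqref{E:mean} and $P\xi_\eps P\to P\xi P$. When $\eps$ is small in terms of $k$, we get w.o.p.
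\begin{equation}\label{E:blocks}
\|PXP-X'\|\le k^{-3}\La^{-1/3},\quad k^2\|PXQ\|^2\le k^{-3}\La^{-1/3},\quad\|QXQ\|=o(k^{-2}).
\end{equation}
By the Cauchy--Schwarz inequality,
\[X\le\big(PXP+10k^2\|PXQ\|^2P\big)+(5k^2)^{-1}Q.\]
By the min-max principle, the $n$th largest eigenvalues of $X$ and $X'$, truncated from below at $(3k^2)^{-1}$, differ by $O(k^{-3}\La^{-1/3})$. This is \eqref{E:red1} for $H_\eps$.

Next let $z=z(\eta)$ and $v=z+k^2$. Then $(1-vX)^{-1}=1+v(H_\eps-z)^{-1}$, and likewise for $X'$. Both inverses have norm $O(k)$. By \eqref{E:blocks}, the $Q$ block of $1-vX$ is $1+o(1)$, and its Schur complement is $1-vX'+O(k^{-1}\La^{-1/3})$. The $P$ blocks of the two inverses therefore differ by $O(k\La^{-1/3})$, and their other blocks are $O(k^{1/2})$. Dividing by $v$ gives \eqref{E:red2} for $H_\eps$. We conclude by letting $\eps\to0$ and using Theorem \ref{T:MvZ}.

\subsection{Proof of Proposition \ref{P:free}}
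The next lemma is a finite-time version of known results on non-focal points \cite{SV,SZ}, and the argument is theirs.

\begin{lemma}\label{L:loop}
For almost every $x\in D$ and every $\chi$ with $\hat\chi\in C_c^\infty(\{0<|t|<T_D\})$,
\[\int\chi(k-\mu)\,de_x(\mu)=o(k^2).\]
\end{lemma}

\begin{proof}
Fix $T<T_D$. We first show that almost no trajectory returns to its starting point $x$ within time $T$. Let $(x^*,\theta^*)$ be the state at time $t$ of the trajectory started from $(x,\theta)$. Near a loop with transversal reflections, the equation $(x^*-x)\cdot\theta^*=0$ defines a smooth function $t(x,\theta)$. Countably many such charts cover these loops. The first variation formula reads $dt=\theta^*\cdot dx^*-\theta\cdot dx$.

The differential of a smooth function vanishes almost everywhere on its zero set. So, almost everywhere on $\{x^*=x\}$, we have $\partial_\theta t=0$ and $\nabla_xt=\theta^*-\theta$. Using this fact again, $\partial_\theta(\theta^*-\theta)=\nabla_x\partial_\theta t=0$ almost everywhere on that set. The tangent planes to $S^2$ at $\theta$ and $\theta^*$ then coincide, so $\theta^*=\pm\theta$. The minus sign occurs only on a null set, since it would give $\partial_\theta(\theta^*+\theta)=0$. Hence almost every loop is periodic, and the loops of length at most $T$ form a null set.

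Call a direction at $x$ \emph{bad} if, for $0<|t|\le T$, its trajectory returns to $x$ or is not as in Theorem \ref{T:classical}-(5). For almost every $x$, the bad directions form a compact null set. Fix such an $x$ and $\alpha>0$. Choose an even $b\in C^\infty(S^2)$, equal to $1$ near the bad directions, with $\|b\|_2\le\alpha$. Let $v=\vartheta\,b(-i\nabla/|\nabla|)\delta_x$, where $\vartheta$ is a cutoff that equals $1$ near $x$ and is supported within distance $\sd(x)/2$ of $x$.

Suppose that $\hat\chi$ is supported in $0<|t|<T$. By propagation of singularities, $[\cos(t\sqrt{H_0})(\delta_x-v)](x)$ is smooth for those $t$. Therefore
\[\int\chi(k-\mu)\,de_x(\mu)=[\chi(k-\sqrt{H_0})v](x)+O(1).\]
Majorize $\mathbf 1_{[0,1]}$ by a Schwartz function whose Fourier transform is supported in $|t|<\sd(x)/2$. By finite speed of propagation, the resulting bound on $\|\Pi_jv\|_2^2$ can be computed in $\R^3$. This gives $\|\Pi_jv\|_2\le C_xj(\alpha+o(1))$. Since $\|\Pi_j\delta_x\|_2\le Cj$, the last display is at most $C_{x,\chi}k^2(\alpha+o(1))$ in modulus. Let $\alpha\to0$, and then let $T\uparrow T_D$ along a sequence.
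\end{proof}

\begin{lemma}\label{L:gap}
Let $r\in L^\infty(\R)$ satisfy $\chi*r'=0$ for all $\chi$ as in Lemma \ref{L:loop}. If $\hat\chi_0\in C_c^\infty(-T_D,T_D)$ equals $1$ near $0$, then $\chi_0*r$ is a constant $\bar r$. The Poisson extension $U$ of $r-\bar r$ to the upper half-plane satisfies
\[|U(u,v)|+v|\nabla U(u,v)|\le C\|r\|_\infty e^{-vT_D/4}.\]
\end{lemma}

\begin{proof}
The function $\chi_0*r$ is bounded and its spectrum lies in $\{0\}$, so it is constant. Rescaling $\chi_0$ shows that $|\bar r|\le C\|r\|_\infty$. The function $r-\bar r$ has no spectrum in $(-T_D,T_D)$.

For $T<T_D$, we may therefore replace the Poisson multiplier $e^{-v|t|}$ on $[-T,T]$ by its tangent lines at $\pm T$. The new multiplier is even, and it is convex and decreasing on $(0,\infty)$. By P\'olya's criterion, it is the Fourier transform of a nonnegative function of mass $(1+vT)e^{-vT}$. Hence $|U(u,v)|\le C\|r\|_\infty e^{-vT_D/2}$. The gradient estimate for harmonic functions completes the proof.
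\end{proof}

We now prove the proposition. Let $r_x(\mu)=e_x(\mu)-\mu^3/6\pi^2$ and $z=z(y)$. Evaluating the contribution of $\mu^3/6\pi^2$ and integrating the rest by parts, we get
\begin{equation}\label{E:ell}
\ell_k(x,y)=\frac{i(\sqrt z-k)}{4\pi k}+\frac1k\int_0^\infty r_x(\mu)\Big[\frac{2\mu}{(\mu^2-z)^2}-\frac{2\mu}{(\mu^2+k^2)^2}\Big]d\mu.
\end{equation}
For $0<y\le k$, Theorem \ref{T:classical}-(2) gives $|\ell_k|\le C(1+(y\sd(x))^{-1})$. Theorem \ref{T:classical}-(1) gives $|\ell_k(x,k)|\le C$ and $|\partial_y\ell_k|\le C(y^{-1}+y^{-2})$. Integrating between $y$ and $\min\{k,1/\sd(x)\}$, we obtain
\begin{equation}\label{E:dom}
|\ell_k(x,y)|\le C\big(y+y^{-1}+|\log\sd(x)|\big).
\end{equation}

Fix $y$, and fix $x$ as in Lemma \ref{L:loop}. Every sequence $k\to\infty$ has a subsequence along which $k^{-2}r_x(k+\cdot)$ converges weakly on compact sets to some $r$, with $\|r\|_\infty\le C/\sd(x)$. All moments of the functions $\chi$ in Lemma \ref{L:loop} vanish, so $r$ satisfies the hypothesis of Lemma \ref{L:gap}. By \eqref{E:ell}, along the subsequence,
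\[|\ell_k(x,y)|\to\frac12\Big|\int\frac{r(u)\,du}{(u-iy/2)^2}\Big|=\frac\pi2|\nabla U(0,y/2)|\le\frac{Ce^{-yT_D/8}}{y\,\sd(x)}.\]
Take the geometric mean of this bound and \eqref{E:dom}, with weights $1/4$ and $3/4$. The result is square integrable on $D$. The reverse Fatou lemma, justified by \eqref{E:dom}, gives the first claim.

For the second, let $r$ be a weak limit of $k^{-2}(N_0-\cW)((k+\cdot)^2)$. It is bounded by Theorem \ref{T:classical}-(3). Integrating Lemma \ref{L:loop} over $x$ by dominated convergence, we see that Lemma \ref{L:gap} applies. Theorem \ref{T:classical}-(4) gives $\bar r=0$. We have
\[\Tr F_y(H_0)=\int N_0(k^2+ykt)\frac{2\,dt}{\pi(1+t^2)^2}.\]
The same average of $\cW$, extended by zero, is $\cW(k^2)+O(k^{3/2})$, because the kernel is even. Along the subsequence, $k^{-2}(\Tr F_y(H_0)-\cW(k^2))$ therefore converges to
\[\int r(yt/2)\frac{2\,dt}{\pi(1+t^2)^2}=(U-v\partial_vU)(0,y/2).\]
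Lemma \ref{L:gap} bounds this as required.

\subsection{Proof of Proposition \ref{P:local}}
We allow $y\in[\eta,\La^2]$ in \eqref{E:G}. The kernels of $G$, $M_0$ and the operator $M$ below are symmetric, because $H_0$ has a real eigenbasis.

\subsubsection{Proof of (1)}
Let $Y=|H_0-k^2|+k\La^2$ on the range of $P$. Summing Theorem \ref{T:classical}-(1) over $j\le K+1$, we get
\[\|Y^{-1/2}\|_{2\to\infty}^2\lesssim K,\qquad\|Y^{-1/2}\|_{2\to4}^2\lesssim\sum_j\frac{j^{2/3}}{|j^2-k^2|+k\La^2}\lesssim k^{-1/3}\log k.\]
By Lemma \ref{L:NCK}, $\|Y^{-1/2}\xi Y^{-1/2}\|\le k^\delta\La^{-1/2}$ w.o.p. Also, $\|Y^{-1/2}(s\ka^2\si_0+V)Y^{-1/2}\|\lesssim1/\La$. Let $G_1$ be the value of $G$ at $y=\La^2$. A Neumann series gives $\|Y^{1/2}G_1Y^{1/2}\|\le2$.

With $v=z(y)-z(\La^2)$, we have $G=G_1+vG_1^2+v^2G_1GG_1$ and $\|G\|\le1/(yk)$. Hence, w.o.p.,
\begin{equation}\label{E:apriori}
\|Y^{1/2}GY^{1/2}\|\lesssim\La^2/y.
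\end{equation}
Consequently,
\begin{equation}\label{E:L4}
|G(x,x)|\lesssim K\La^2/y,\qquad\|G\delta_x\|_4^4\lesssim k^{4/3}\La^{10}\log^2k=o(k^{3/2}).
\end{equation}
The kernel of $G$ is always $O(K^3)$, so the exceptional event does not affect moments. The derivative of $G(x,x)$ with respect to $\xi(x')$ is $-\sqrt s\,\ka G(x,x')^2$. The Gaussian Poincar\'e inequality now gives (1).

\subsubsection{The Self-Consistent Equation}
Since $\Im m\ge0$, we can define
\[M=\big(P(H_0+B)P-z(y)\big)^{-1},\qquad B=V-s\ka^2(m-\si_0),\]
and $\|M\|\le1/(yk)$. With $w=yk+s\ka^2\Im m$, we have the Ward identities
\begin{equation}\label{E:Ward}
\int|M(x,x')|^2w(x')\,dx'=\Im M(x,x),\qquad yk\,\|G\delta_x\|_2^2=\Im G(x,x).
\end{equation}
The resolvent identity reads $G-M=-M(\sqrt s\,\ka\xi+s\ka^2m)G$. Gaussian integration by parts turns it into
\[\E G-M=s\ka^2M\,\E[(G_\dg-m)G].\]
By (1), \eqref{E:Ward} and the Cauchy--Schwarz inequality, $|m-M_\dg|\lesssim k^{-1/4}(\Im M_\dg\,\Im m)^{1/2}$. Since $\Im M_\dg\le\Im m+|m-M_\dg|$ and $\Im m\lesssim k\La^3$, it follows that
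\begin{equation}\label{E:SCE}
\|m-M_\dg\|_\infty\le k^{4/5}.
\end{equation}

\subsubsection{Proof of (2)}
For $1\le y\le k$, Theorem \ref{T:classical}-(1) gives $\Im m_0\le Ck$. As for any diagonal resolvent entry, $|\partial_ym_0|\le\Im m_0/y$. Hence $|m_0-\si_0|\le Ck(1+\log y)$ for $\tau\le y\le k$.

Suppose that $\|B\|_\infty\le yk$ at some $y\ge\tau$. Expanding $M$ to second order around $P(H_0-z(y))^{-1}$, we get
\[|M_\dg-m_0|\le\frac{\Im m_0}{yk}\big(\|B\|_\infty+\|B\|_\infty^2\|M\|\big)\le Ck.\]
By \eqref{E:SCE}, $|m-m_0|\le Ck$, and so $\|B\|_\infty\le Ak+C\tau k(1+\log y)$. This is at most $yk/2$ when $y\ge y_A:=C_1(A+\tau^2)$, with $C_1$ large in terms of $D$.

At $y=\La^2$, \eqref{E:L4} gives $\|B\|_\infty\lesssim K$, so the supposition holds there. By continuity in $y$, it holds on $[y_A,\La^2]$. At $y=y_A$, we thus have $\Im m\le Ck$ and $|m-\si_0|\le Ck(1+\log y_A)$.

By the spectral theorem, $y\Im m$ increases with $y$, and $|\partial_ym|\le\Im m/y$. Hence $|\partial_ym|\le Cky_A/y^2$ for $y\le y_A$. Integrating this bound proves (2).

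\subsubsection{Proof of (3)}
Let $u=m-\si_0-\gamma$. Since $\ka^2\gamma=i\om k$, our choice of $y$ gives $M^{-1}=M_0^{-1}-s\ka^2PuP$. Thus $M-M_0=s\ka^2M_0uM$, and \eqref{E:SCE} yields
\begin{equation}\label{E:u}
|u(x)|\le|u_0(x)|+k^{4/5}+s\ka^2\int|M_0(x,x')M(x,x')u(x')|\,dx'.
\end{equation}
By \eqref{E:Ward}, \eqref{E:SCE} and the Ward identity for $M_0$,
\[s\ka^2\int|M(x,x')|^2w(x)\,dx\le w(x'),\qquad\ka^2\int|M_0(x,x')|^2dx=\frac{\om+\ka^2\Im u_0(x')/k}{\eta+\om}.\]
The square root of the last expression is at most $1-\frac{\eta-\ka^2|u_0(x')|/k}{2(\eta+\om)}$. Multiply \eqref{E:u} by $\sqrt{w(x)}$, integrate, and use the Cauchy--Schwarz inequality in $x$. After rearranging, we get
\[\eta\int\sqrt w\,|u|\le2\tau\int\sqrt w\,(|u_0|+k^{4/5})+\frac{\ka^2}k\int\sqrt w\,|u||u_0|.\]
By (2), $|u|\le Ck\tau^2/\eta$ and $\eta k\le w\le Ck\tau^3/\eta$. Therefore $\|u\|_1\le C(\tau/\eta)^5(\|u_0\|_1+k^{4/5})$, and (3) follows from \eqref{E:det}.

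\section{Proof of Theorem \ref{T:Weyl}: The Counting Function}\label{S:Weyl}

\subsection{Outline}
Write $X\approx X'$ if $|X-X'|\le Ck^2(\tau/\eta)^9\cE+o(k^2)$. Let $z=z(\eta)$, and define
\[f_\pm(\la)=F_\eta(\la)\pm C_0\,\eta k\Im\frac1{\la-z}.\]
The function $F(t)$ is within $O(|t|^{-3})$ of $\mathbf 1_{\{t\le0\}}$. We can therefore fix an absolute constant $C_0$ such that
\begin{equation}\label{E:fpm}
f_-\le\mathbf 1_{(-\infty,k^2-2\eta k]},\qquad\mathbf 1_{(-\infty,k^2+2\eta k]}\le f_+,\qquad|f_\pm'(\la)|\le C\Im\frac1{\la-z}.
\end{equation}
We first compute $\E\Tr f_\pm(\bH_{1,0})$. We then replace $\bH_{1,0}$ by $\bH$, and finally remove the expectation.

\subsection{Interpolation at Constant Damping}
Let $z_s=z(\eta+(1-s)\om)$ and $G_s=(\bH_{s,0}-z_s)^{-1}$. Define
\[L(s)=\E\Tr\log(\bH_{s,0}-z_s).\]
We have $\partial_s(\bH_{s,0}-z_s)=P\big(\frac{\ka}{2\sqrt s}\xi+\ka^2(\si_0+\gamma)\big)P$. By Gaussian integration by parts,
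\begin{align*}
L'(s)&=\ka^2\int_D\E\Big[(\si_0+\gamma)(G_s)_\dg-\frac12(G_s)_\dg^2\Big]\\
&=\frac{\ka^2}2\int_D(\si_0+\gamma)^2-\frac{\ka^2}2\int_D\E\big[((G_s)_\dg-\si_0-\gamma)^2\big].
\end{align*}
With $u=\E(G_s)_\dg-\si_0-\gamma$, the last term has modulus at most $\ka^2(\|u\|_\infty\|u\|_1+|D|k^{3/2})$. This is $\approx0$ by Proposition \ref{P:local}. Hence
\[\Im\big(L(1)-L(0)\big)\approx\om k\int_D\si_0.\]
The same proposition gives $\tau k\,\E\Re\Tr G_s\approx\tau k\int_D\si_0$. By \eqref{E:Pleijel},
\[\E\Tr F_\eta(\bH_{1,0})-\Tr PF_{\eta+\om}(H_0)\approx\frac k\pi\big(-\om-\eta+(\eta+\om)\big)\int_D\si_0=0.\]
We have $\Tr QF_{\eta+\om}(H_0)\lesssim\sum_{j>K}j^2(k/j^2)^3\lesssim1$. Proposition \ref{P:free} thus gives $\E\Tr F_\eta(\bH_{1,0})\approx\cW(k^2)$. Moreover, $\eta k\,\E\Im\Tr G_1\approx\eta k^2|D|/4\pi$. Therefore
\begin{equation}\label{E:model}
\E\Tr f_\pm(\bH_{1,0})\approx\cW(k^2)\pm\frac{C_0|D|}{4\pi}\eta k^2.
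\end{equation}

\subsection{The Boundary Layer}
We have $\bH=\bH_{1,V}$ with $V=\ka^2(\si-\si_0)$. Near $\partial D$, this potential need not be $O(k)$, so we add it one level at a time. For $0\le A\le\|V\|_\infty/k$, let $V_A$ be the truncation of $V$ to $[-Ak,Ak]$, and let $G^A=(\bH_{1,V_A}-z)^{-1}$. Then $|\partial_AV_A|\le k\mathbf 1_{\{|V|>Ak\}}$. By Proposition \ref{P:local}-(2),
\begin{align*}
I&:=k\int dA\int_{\{|V|>Ak\}}\E\Im G^A(x,x)\,dx\\
&\le\frac{Ck^2}\eta\int(A+\tau^2)\,|\{|V|>Ak\}|\,dA\le\frac C\eta\big(\|V\|_2^2+\tau^2k\|V\|_1\big).
\end{align*}
Thus $I\approx0$ by \eqref{E:det}.

We have $\partial_A\Tr f_\pm(\bH_{1,V_A})=\int_Df_\pm'(\bH_{1,V_A})_\dg\,\partial_AV_A$. By \eqref{E:fpm}, replacing $\bH_{1,0}$ by $\bH$ changes $\E\Tr f_\pm$ by at most $CI$. So \eqref{E:model} holds for $\bH$.

For later use, note that $\partial_AG^A=-G^A(\partial_AV_A)G^A$. Together with \eqref{E:Ward}, this gives a bound in trace norm:
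\begin{equation}\label{E:trnorm}
\E\|(\bH-z)^{-1}-(\bH_{1,0}-z)^{-1}\|_{\mathrm{tr}}\le I/(\eta k).
\end{equation}

\subsection{Conclusion}
By the Poincar\'e inequality, \eqref{E:fpm} and Proposition \ref{P:local}-(1),
\[\Var[\Tr f_\pm(\bH)]\le\ka^2\,\E\|f_\pm'(\bH)_\dg\|_2^2\lesssim k^2\La^6.\]
Restrict $k$ to $\frac\eta4\mathbb N$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely $\Tr f_\pm(\bH)$ is within $k^{1.9}$ of its mean for all large $k$. Likewise, the conclusions of Proposition \ref{P:red} hold for all large $k$.

Every large $\la$ is within $\eta k$ of $k^2$ for one of these $k$. For that $k$, \eqref{E:red1} and \eqref{E:fpm} give
\[\Tr f_-(\bH)\le N(\la)\le\Tr f_+(\bH).\]
Also $|\cW(\la)-\cW(k^2)|\le C\eta k^2$. We conclude that, almost surely,
\[\limsup_{\la\to\infty}\frac{|N(\la)-\cW(\la)|}\la\le C\eta+C(\tau/\eta)^9\cE.\]
If $T_D=\infty$, then $\cE=0$, and we let $\eta\to0$ along a sequence. Otherwise we take $\eta=\cE^{1/10}$, which gives the bound $C(1+\ka^2)^9e^{-\om T_D/320}$. Since $T_D>0$, half of the exponent absorbs the polynomial factor. This proves \eqref{E:main}.

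\section{Proof of Theorem \ref{T:QE}: The Eigenfunctions}\label{S:QE}

\subsection{Outline}
Now $\cE=0$. We may assume that $\varphi$ is real, $\int_D\varphi=0$ and $\|\varphi\|_\infty\le1$. Let $z=z(\eta)$. For a self-adjoint operator $X$, set
\[Z(X)=\Tr\big[(\varphi\Im(X-z)^{-1})^2\big].\]
Its expansion in an eigenbasis has nonnegative terms. Keeping the diagonal ones, we get
\begin{equation}\label{E:Zdiag}
\sum_{|\la_n-k^2|\le\eta k}\langle\psi_n,\varphi\psi_n\rangle^2\le4\eta^2k^2Z(H).
\end{equation}
Let $G=(\bH_{1,0}-z)^{-1}$, and let $G^\sharp$ stand for $G$ or $G^*$, with the same convention for $M_0$. The main step is to show that, in both cases,
\begin{equation}\label{E:goal}
\lim_{\eta\to0}\limsup_{k\to\infty}\ \eta\,\big|\E\Tr[\varphi G\varphi G^\sharp]\big|=0.
\end{equation}

\subsection{An Energy Identity}
Let $S=G\varphi G^\sharp$ and $b=\varphi+\ka^2\E S_\dg$. By \eqref{E:Ward} and Proposition \ref{P:local}-(2),
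\[\|b\|_\infty\lesssim1,\qquad\E\|G\|_\HS^2\lesssim1,\qquad\E\|S\|_\HS^2\lesssim k^{-2}.\]
By \eqref{E:apriori}, $\|Y^{1/2}SY^{1/2}\|\lesssim\La^2/k$ w.o.p. Hence $kS$ and $kS^*$ obey the $L^4$ bound in \eqref{E:L4}. The derivative of $S(x,x)$ with respect to $\xi(x')$ is
\[-\ka G(x,x')S(x',x)-\ka S(x,x')G^\sharp(x',x).\]
The Poincar\'e inequality thus gives $\Var[S(x,x)]\lesssim k^{-1/2}$.

Let $\hat u=G_\dg-\si_0-\gamma$. By Proposition \ref{P:local}, $\E\|\hat u\|_2^2=o(k^2)$. Start from
\[G=M_0-M_0(\ka\xi+\ka^2\si_0+\ka^2\gamma)G\]
and integrate by parts. This yields
\[\E G=M_0+\ka^2M_0\,\E[\hat uG],\qquad\E S=M_0\,\E[(\varphi+\ka^2S_\dg)G^\sharp]+\ka^2M_0\,\E[\hat uS].\]
For every function $f$, Theorem \ref{T:classical}-(1) gives $\|M_0f\|_\HS\lesssim\|f\|_2$. The first identity then implies $\|\E G-M_0\|_\HS=o(1)$, and the second implies
\[\|\E S-M_0bM_0^\sharp\|_{\mathrm{tr}}=o(1).\]
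Testing against $\bar b$, we get
\[\|b\|_2^2=\int_D\varphi\bar b+\ka^2\Tr[\bar bM_0bM_0^\sharp]+o(1).\]
By the Ward identity for $M_0$ and \eqref{E:det}, $\ka^2\|M_0b\|_\HS^2=\frac\om{\eta+\om}\|b\|_2^2+o(1)$. Taking real parts and completing the square,
\begin{equation}\label{E:energy}
\frac\eta{\eta+\om}\|b\|_2^2+\frac{\ka^2}2\big\|M_0b-b(M_0^\sharp)^*\big\|_\HS^2=\Re\int_D\varphi\bar b+o(1).
\end{equation}

The eigenvalues of $M_0$ lie in the closed upper half-plane, where $|v-\overline{v'}|\ge|v-v'|$. In both cases, the Hilbert--Schmidt norm in \eqref{E:energy} is therefore at least $\|[M_0,b]\|_\HS$. Let $\tilde M=(H_0-z(\eta+\om))^{-1}$, so that $\|\tilde M-M_0\|_\HS^2\lesssim1/K$. For $\beta=\eta b$, \eqref{E:energy} gives
\begin{equation}\label{E:betabounds}
\|\beta\|_2\le C_\ka+o(1),\qquad\|[\tilde M,\beta]\|_\HS^2\le C_\ka\eta+o(1),
\end{equation}
where $C_\ka$ does not depend on $\eta$.

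\subsection{Almost Commuting Functions Are Almost Constant}
Let $t_1>0$ and $\vartheta\in C_c^\infty(0,t_1)$. Define
\[\Psi(\mu)=\int e^{ikt}\vartheta(t)\frac{\sin t\mu}\mu\,dt.\]
By finite speed of propagation and Kirchhoff's formula, when $\sd(x)>t_1$ the kernel of $\Psi(\sqrt{H_0})$ is
\[\frac{e^{ik|x-x'|}\vartheta(|x-x'|)}{4\pi|x-x'|}.\]
Use the variable $v=(\mu^2-k^2)/k$, and let $\langle v\rangle=\sqrt{1+v^2}$. Since $\hat\vartheta$ decays rapidly, $|k\Psi|\le C_\vartheta\langle v\rangle^{-1}$ and $|\partial_v(k\Psi)|\le C_\vartheta\langle v\rangle^{-2}$ for $\mu^2\ge\inf\mathrm{spec}(H_0)$. It follows that
\[|\Psi(\mu)-\Psi(\mu')|\le\frac{C_\vartheta|v-v'|}{k\langle v\rangle\langle v'\rangle}\le C_{\vartheta,\ka}\Big|\frac1{\mu^2-z(\eta+\om)}-\frac1{\mu'^2-z(\eta+\om)}\Big|,\]
uniformly in $\eta\le1$. Computing in an eigenbasis of $H_0$, we get
\[\|[\Psi(\sqrt{H_0}),\beta]\|_\HS\le C_{\vartheta,\ka}\|[\tilde M,\beta]\|_\HS.\]
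By \eqref{E:betabounds},
\[\iint_{\sd(x)>t_1}\frac{|\vartheta(|x-x'|)|^2}{|x-x'|^2}\,|\beta(x)-\beta(x')|^2\,dx\,dx'\le C_{\vartheta,\ka}\,\eta+o(1).\]

The left side is a weakly lower semicontinuous functional of $\beta\in L^2(D)$ that does not depend on $k$ or $\eta$. Let $\beta_0$ be any weak limit point of $\beta$, as first $k\to\infty$ and then $\eta\to0$. Since $t_1$ and $\vartheta$ are arbitrary, $\beta_0(x)=\beta_0(x')$ for almost all pairs with $|x-x'|<\sd(x)$. As $D$ is connected, $\beta_0$ is constant. Hence $\int_D\varphi\beta_0=0$. Since
\[\int_D\varphi\beta=\eta\|\varphi\|_2^2+\eta\ka^2\,\E\Tr[\varphi G\varphi G^\sharp],\]
this proves \eqref{E:goal}.

\subsection{Conclusion}
We have
\[Z(\bH_{1,0})=\tfrac12\Re\Tr[\varphi G\varphi G^*-\varphi G\varphi G].\]
By \eqref{E:trnorm} and $I=o(k^2)$, also $\E Z(\bH)=\E Z(\bH_{1,0})+o(1)$. Thus \eqref{E:goal} shows that
\[\alpha(\eta):=\limsup_{k\to\infty}\eta\,\E Z(\bH)\to0\qquad\text{as }\eta\to0.\]

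By \eqref{E:Ward}, the derivative of $Z(\bH)$ with respect to $\xi(x)$ is $O\big(k^{-2}|(\bH-z)^{-1}(x,x)|\big)$. Hence $\Var[Z(\bH)]\lesssim k^{-2}\La^6$. Along $k\in\frac\eta4\mathbb N$, we therefore have $Z(\bH)-\E Z(\bH)\to0$ almost surely.

Along the same sequence, almost surely, $\Tr\Im(\bH-z)^{-1}=O(k)$ by the bounds on $\Tr f_\pm(\bH)$. Also $\Tr\Im(H-z)^{-1}=O(k)$ by Theorem \ref{T:Weyl}. So \eqref{E:red2} gives $Z(H)-Z(\bH)\to0$ almost surely.

Finally, cover $[\la,\la+\sqrt\la]$ by at most $C/\eta$ of the intervals $[k^2-\eta k,k^2+\eta k]$, and apply \eqref{E:Zdiag}. Almost surely,
\[\limsup_{\la\to\infty}\frac1\la\sum_{\la\le\la_n\le\la+\sqrt\la}\langle\psi_n,\varphi\psi_n\rangle^2\le C\alpha(\eta).\]
Letting $\eta\to0$ along a sequence completes the proof of Theorem \ref{T:QE}.

\end{document}
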